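# The Bodirsky–Pinsker conjecture for structures of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bodirsky–Pinsker conjecture for every structure whose automorphism group has polynomially many orbits on $n$-element sets. In particular, every finite constraint language definable with parameters in $(\mathbb Q;<)$ has a CSP that is in P or NP-complete. The proof transfers the alignment of minima used by Brunar, Pinsker and Schöbi from the edges of a digraph to the constraints of an instance, and combines it with absorption theory.

## 1. Introduction

For a structure $\Gamma$ with finite relational signature, $\mathrm{CSP}(\Gamma)$ asks whether a given finite structure maps homomorphically to $\Gamma$. We say that $\Gamma$ *pp-constructs* $\Delta$ if $\Delta$ is homomorphically equivalent to a structure with a primitive positive (pp) interpretation in $\Gamma$. If $\Gamma$ pp-constructs $K_3$, then $\mathrm{CSP}(\Gamma)$ is NP-hard [2]. The Bodirsky–Pinsker conjecture says that otherwise $\mathrm{CSP}(\Gamma)$ is in P, provided $\Gamma$ is a first-order reduct of a finitely bounded homogeneous structure (see [4]).

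A countable structure has *polynomial growth* if the number of orbits of its automorphism group on $n$-element subsets is bounded by a polynomial in $n$. These structures lie in the scope of the conjecture, and Bodor [13] proposed verifying the conjecture for them. The following results were known.

- The conjecture holds for finite structures (Bulatov [15], Zhuk [19]).
- It holds for *temporal* structures, which are definable without parameters in $(\mathbb Q;<)$ (Bodirsky and Kára [8]).
- It holds for reducts of unary structures (Bodirsky and Mottet [10]), and more generally for $\omega$-categorical monadically stable structures (Bodor [12]).
- There is a dichotomy for several independent orders when the order to which each variable belongs is prescribed (Bodirsky, Jonsson, Martin, Mottet and Semanišinová [6]).
- Most recently, Bodirsky and Grzywaczyk [5] studied *finite-on-top-of-temporal* structures. These are the first-order expansions of $k$ named copies of $(\mathbb Q;<)$ with the relation "in the same copy". They showed that the CSP is definable in fixed-point logic with counting exactly when the structure pp-constructs neither a finite affine structure nor the ternary relation "the minimum is attained exactly twice". This gives a polynomial-time algorithm in that case.

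We settle the whole class.

**Theorem.** *Let $\Gamma$ be a countable structure with finite relational signature and polynomial growth. If $\Gamma$ pp-constructs $K_3$, then $\mathrm{CSP}(\Gamma)$ is NP-complete. Otherwise it is in P.*

**Corollary.** *This dichotomy holds for all finite languages definable with parameters in $(\mathbb Q;<)$, and for all finite-signature first-order reducts of finite-on-top-of-temporal structures.*

In both cases the orbit of a finite set is determined by how many of its elements lie in each of finitely many points and intervals, so the growth is polynomial. To our knowledge, both cases of the corollary are new.

**Method.** Brunar, Pinsker and Schöbi [14] construct pseudo-loops in temporal digraphs in two steps. They apply polymorphisms until the components of an edge agree on their sets of minimal coordinates. They then cut at the minimum and recurse, using tuples of finest kernel when the polymorphisms are injective. We do the same with one tuple for each constraint of an instance.

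The new difficulty is that each variable must also choose a *colour*, which determines the order in which it lies. We isolate a family of *stable* colourings and prove, by simultaneous induction, that all of them are realised by solutions. To align minima for one stable colouring, we use partial solutions for the others.

Several other ideas are borrowed. Free sets come from [8] and sampling from [9]. Singleton and affine tests on samples come from Mottet [18] and Zhuk [20]. Applying a polymorphism term to consistency certificates appears in [5]. Lemma 2 adapts an argument for equality languages [7], and Lemma 4 adapts the mashups of [10]. The chains of subalgebras in Section 4 are modelled on Zhuk's reductions [19].

## 2. Tools and a normal form

We use the following results.

**(T1)** [2, 4] Every $\omega$-categorical structure is homomorphically equivalent to a *model-complete core*: a finite or $\omega$-categorical structure in which every endomorphism agrees on each finite set with an automorphism. The polymorphisms of such a core preserve all orbits of tuples. Its expansions by finitely many singleton relations are model-complete cores and are pp-constructible in it. In an $\omega$-categorical structure, a nonempty relation is pp-definable if and only if all polymorphisms preserve it.

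**(T2)** [3] A model-complete core that does not pp-construct $K_3$ has a *pseudo-Siggers* polymorphism $s$. That is, for every finite set $Y$ there is an automorphism $\beta$ with
$$\beta s(x,y,x,z,y,z)=s(y,x,z,x,z,y)\qquad(x,y,z\in Y).$$

**(T3)** [17], [13, Theorem 1.6] If $\Gamma$ has polynomial growth, then the pointwise stabiliser of some finite set in $\mathrm{Aut}(\Gamma)$ is a finite direct product. Its factors act on disjoint *components* of three kinds:

- a *point*, with the trivial group;
- a *line* $\mathbb Q$, with the group $\mathrm{Aut}(\mathbb Q;<)$;
- a *bundle* $\Phi\times\mathbb Q$, with the full wreath product $H\wr\mathrm{Sym}(\mathbb Q)$, where $\Phi$ is finite and $H\le\mathrm{Sym}(\Phi)$.

The statement in [13] has a cellular structure in place of the points and bundles. Its group has a closed subgroup of finite index that is a product of the above form. That subgroup is open, so fixing finitely many more points and sets $\Phi\times\{q\}$ gives (T3).

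**(T4)** [11] Let an extremely amenable permutation group $G_1$ act on a countable set $X$, and an oligomorphic group $G_2$ on a countable set $Y$. For every $f:X\to Y$, the pointwise closure of $G_2fG_1$ contains a function that maps tuples in one $G_1$-orbit to tuples in one $G_2$-orbit. We call it a *canonisation* of $f$. Finite powers of $\mathrm{Aut}(\mathbb Q;<)$ are extremely amenable.

**(T5)** [8], as stated in [14]. A temporal structure that contains $<$ and does not pp-construct $K_3$ is preserved by one of the binary operations $\min$, $\mathrm{mi}$, $\mathrm{mx}$, $\mathrm{ll}$, possibly after reversing the order.

We need only the following properties of these operations. The *min-set* of a tuple is the set of coordinates where it is minimal. Call $m$ *min-leading* if $\min(x,y)<\min(x',y')$ implies $m(x,y)<m(x',y')$.

- The operations $\min,\mathrm{mi},\mathrm{mx}$ are min-leading. The weak orders they induce on $\mathbb Q^2$ are invariant under the diagonal action of $\mathrm{Aut}(\mathbb Q;<)$.
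- Applied to tuples with equal minima and min-sets $Z,Z'$, they give the min-sets $Z\cup Z'$, $Z\cap Z'$ and $Z\triangle Z'$, respectively, whenever that set is nonempty.
- The operation $\mathrm{ll}$ is injective. Its translate $\mathrm{ll}_q$ satisfies $\mathrm{ll}_q(x,y)<\mathrm{ll}_q(x',y')$ if $x\le q$ and $x<x'$, and also if $x,x'>q$ and $y<y'$.

**(T6)** An operation of arity at least two is *cyclic* if it is idempotent and invariant under cyclic shifts of its arguments. A finite idempotent algebra without a cyclic term has a subalgebra with a two-element quotient on which all operations are projections [1, 16]. The CSP of a finite structure with a cyclic polymorphism is in P [15, 19].

We also use the Absorption Theorem, stated in Section 4.

### The normal form

Polynomial growth passes to the model-complete core $\Delta$ of $\Gamma$. Take homomorphisms $i:\Delta\to\Gamma$ and $h:\Gamma\to\Delta$. Then $i$ is injective. If $\alpha i(X)=i(Y)$ for finite sets $X,Y$ and $\alpha\in\mathrm{Aut}(\Gamma)$, then the endomorphisms $h\alpha i$ and $hi$ map $X$ and $Y$ onto the same set. Hence $X$ and $Y$ lie in one orbit.

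By (T1) and (T3), for the tractability statement we may therefore assume:

> $\Gamma$ is a model-complete core with domain $D$, it does not pp-construct $K_3$, and $\mathrm{Aut}(\Gamma)$ is exactly a product as in (T3).

Give each point and each line its own *colour*. In a bundle, give $(a,q)$ the colour $a$, using different colours for different bundles. Let $A$ be the finite set of colours, $\mathrm{col}:D\to A$ the colour map, and $D_a=\mathrm{col}^{-1}(a)$.

Elements of infinite components have a *position* in $\mathbb Q$. The *fibres* are the sets $\Phi\times\{q\}$ in bundles and the singletons elsewhere. Write $x\sim y$ if $x,y$ lie in one fibre.

Let $G\le\mathrm{Aut}(\Gamma)$ be the group preserving colours and the order of positions in each component. It is oligomorphic and is a finite power of $\mathrm{Aut}(\mathbb Q;<)$. Unqualified, "orbit" refers to $\mathrm{Aut}(\Gamma)$. Any colour-preserving map given by order embeddings on the lines and injections of positions on the bundles is an endomorphism.

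## 3. Polymorphisms

We always apply (T4) with $G_2=G$. An $n$-ary polymorphism is *canonical* if it has the property in (T4) for $G_1=G^n$. This is our default choice of $G_1$.

Let $\mathcal K$ be the clone of polymorphisms that induce an idempotent operation on $A$. We denote the induced operation by the same letter. Let $\mathcal C\subseteq\mathcal K$ be the clone of canonical members of $\mathcal K$.

Every canonical polymorphism $f$ acts on colours. The endomorphism $f(x,\dots,x)$ permutes the colours of each bundle by an element of its group $H$. Composing $f$ with the automorphism that undoes these permutations on all fibres gives a member of $\mathcal C$. We call this *normalising* $f$.

Fix a pseudo-Siggers polymorphism $s$. Canonising for the diagonal action of $G$ preserves the property in (T2), so we assume that $s$ is canonical for that action.

By *compactness* we mean the usual application of König's lemma: from polymorphisms having a $G$-invariant property on larger and larger finite sets, we obtain one having it on all finite sets.

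For $f\in\mathcal C$ and a colour $a$ of an infinite component $C$, the restriction of $f$ to $D_a^n$ gives a map $f_C:\mathbb Q^n\to\mathbb Q$ on positions. It does not depend on $a$, because $f$ preserves the orbit of $((a,q),(b,q))$.

Argument $i$ *dominates* $f$ on $C$ if $q_i<r_i$ always implies $f_C(\bar q)<f_C(\bar r)$, or always implies $f_C(\bar q)>f_C(\bar r)$. On a line only the first alternative occurs, since $f$ preserves $<$. If $i$ dominates $f$ and $l$ dominates $g_i$, then $l$ dominates $f(g_1,\dots,g_n)$.

**Lemma 1.** *Let $f\in\mathcal C$, and let $a$ be a colour of an infinite component $C$.*

1. *Some argument dominates $f$ on $C$.*
2. *Suppose $f_C$ depends on argument $i$. If $\bar x\in D_a^n$, $\bar y\in D^n$ and $f(\bar x)\sim f(\bar y)$, then $x_i\sim y_i$.*
3. *Suppose $C$ is a line and argument $1$ dominates. Let $\bar x,\bar x'\in D_a^n$ and $\bar y\in D^n$ satisfy $x_1=x_1'\ne y_1$. Then $f(\bar y)$ is not in the closed interval between $f(\bar x)$ and $f(\bar x')$.*

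*Proof.* (1) The comparison of $f_C(\bar q)$ with $f_C(\bar r)$ depends only on the signs of $\bar r-\bar q$. It thus defines a translation-invariant total preorder $\preceq$ on $\mathbb Q^n$. This preorder is nontrivial because $\Gamma$ is a model-complete core.

Let $e$ be greatest among the signed unit vectors, say $e=\pm e_i$. Then $e\succ0$. A vector whose $i$-th entry has the sign of $e$ has the same signs as some $ne+\sum_{l\ne i}\delta_le_l$ with $\delta_l\in\{0,\pm1\}$. The latter vector is $\succeq e\succ0$. So $i$ dominates.

(2) Otherwise choose $\alpha\in G$ fixing $y_i$ and moving $x_i$. By canonicity, replacing $x_i$ with $\alpha x_i$ leaves the value in the fibre of $f(\bar y)$. By canonicity again, $f_C$ does not depend on argument $i$.

(3) Choose $\alpha\in G$ fixing $y_1$ and moving $x_1$. If $f(\bar y)$ were in the interval, canonicity would also put it in the interval obtained by replacing $x_1$ with $\alpha x_1$. By domination these intervals are disjoint. ∎

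Say that $f$ is *injective on $C$* if $f_C$ is injective. Call $C$ *injective* if some binary member of $\mathcal C$ is injective on it. If $C$ is not injective, then every $f_C$ depends on just one argument. Otherwise Lemma 1(2) would give an injective binary operation by identifying variables.

For binary operations put
$$(g'*g)(x,y)=g'(g(x,y),g(y,x)).$$
This product is associative. By Lemma 1(1), if $g,g'\in\mathcal C$ and one of them is injective on $C$, then so is $g'*g$.

**Lemma 2.** *Every bundle is injective.*

*Proof.* Let $\Omega$ be an orbit of elements of the bundle. The relation $\not\sim$ on $\Omega$ is an orbit, so it is pp-definable.

The fibre of $s(\bar x)$, for $\bar x\in\Omega^6$, depends on at least two arguments. Suppose it depended only on argument $i$. The two sides of (T2) have different variables in that place. Moving one of these variables to another fibre would change the fibre of just one side, which is impossible.

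So there are an index $i$, tuples $\bar x,\bar x'$ differing only at $i$, and tuples $\bar y,\bar y'$ agreeing at $i$, with
$$s(\bar x)\not\sim s(\bar x'),\qquad s(\bar y)\not\sim s(\bar y').$$
We may assume $x_i\not\sim x_i'$: putting an element of a fresh fibre at $i$ gives a value separated from at least one of the two old values. Similarly, we may assume $y_l\not\sim y_l'$ for all $l\ne i$. By diagonal canonicity, we may move $\bar y,\bar y'$ so that they share no fibre with $\bar x,\bar x'$.

*Claim. No pp-definable $Z\subseteq\Omega^4$ implies $z_1\sim z_2\lor z_3\sim z_4$ without implying one of the two disjuncts.*

Suppose $Z$ does. Take $t,t'\in Z$ with $t_3\not\sim t_4$ and $t_1'\not\sim t_2'$. Then $t_1\sim t_2$ and $t_3'\sim t_4'$. Swapping coordinates within the two pairs, assume $t_3\not\sim t_1$ and $t_1'\not\sim t_3'$. Define $Z'(x,x',y,y')$ by
$$\exists v,w\ \ Z(x,v,y,w)\land Z(x',v,y,w)\land Z(x,v,y',w)\land Z(x',v,y',w).$$
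This still implies $x\sim x'\lor y\sim y'$.

Moving $t_3$ to a fresh fibre while fixing $t_1,t_2,t_4$ shows that $Z'$ contains the orbit of all tuples $(x,x,y,y')$ meeting three fibres. Likewise it contains all $(x,x',y,y)$ meeting three fibres. Hence it contains all six tuples $(x_l,x_l',y_l,y_l')$, but not their image under $s$. This proves the claim.

Now take a finite $Y\subseteq\Omega$. The restrictions of binary polymorphisms to $Y^2$ form a pp-definable relation in $\Omega^{Y^2}$. Suppose no tuple of it puts all coordinates in distinct fibres. Choose a minimal set of pairs of distinct coordinates that cannot be separated simultaneously. It has at least two members, since any single pair is separated by a projection. Impose $\not\sim$ on all but two of the pairs and project onto those two. The resulting relation contradicts the claim.

Compactness, canonisation and normalisation finish the proof. ∎

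**Lemma 3.** *After reversing the order of some lines, the following hold.*

1. *Some binary $\lambda\in\mathcal C$ is dominated by its first argument on all infinite components, is injective on all injective components, and orders pairs lexicographically on all injective lines.*
2. *For every line $D_a$ there is a binary $\mu_a\in\mathcal K$ that is min-leading on $D_a$ and dominated by its second argument on all other lines. Moreover, $\mu_a(\varepsilon x,\varepsilon'y)\in\mathcal C$ whenever $\varepsilon,\varepsilon'$ embed $D_a$ into disjoint intervals and fix everything else.*
3. *For every line $D_a$, one of the operations $\cup,\cap,\triangle$ has the following property: the min-sets of any $\mathcal K$-invariant relation on $D_a$, together with $\varnothing$, are closed under it. For an injective line, $\cap$ has this property.*

*Proof.* Fix a line $D_a$. By (T5), after a possible reversal, some $o\in\{\min,\mathrm{mi},\mathrm{mx},\mathrm{ll}\}$ preserves all pp-definable relations on $D_a$. Otherwise finitely many of these relations would pp-construct $K_3$. By (T1), $o$ agrees with a polymorphism on each finite subset of $D_a^2$. If $o=\mathrm{ll}$, compactness, canonisation and normalisation show that $D_a$ is injective.

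(1) Let $p$ be a $*$-product containing an injective operation for each injective component, or a projection if there are none. Put $\lambda_0=p*p$. It is dominated by its first argument everywhere. On an injective line, $\lambda_0(x,y)$ is strictly monotone in $y$, in a direction independent of $x$. Hence $\lambda(x,y)=\lambda_0(x,\lambda_0(x,y))$ works.

(2) On each finite subset of $D_a$, some polymorphism is min-leading. This is clear unless $o=\mathrm{ll}$. In that case, on $\{1,\dots,N\}$, define
$$m_{N+1}(x,y)=y,\qquad m_q(x,y)=\mathrm{ll}_q\bigl(x,\mathrm{ll}_q(y,m_{q+1}(x,y))\bigr).$$
Downward induction gives $m_q(x,y)<m_q(x',y')$ whenever $q\le\min(x,y)<\min(x',y')$. So $m_1$ is min-leading.

By compactness, some polymorphism $m$ is min-leading on all of $D_a$. If $o\ne\mathrm{ll}$, we choose it to induce the same weak order on $D_a^2$ as $o$. Canonise $m$ for the group
$$G_a=\{(\alpha,\alpha')\in G^2:\alpha,\alpha'\text{ agree on }D_a\}.$$
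The properties of $m$ on $D_a$ survive. It now acts on colours, so we can normalise it to lie in $\mathcal K$. Then $m(\varepsilon x,\varepsilon'y)\in\mathcal C$, so $m$ has a dominating argument on every other line.

The operation $m(m(y,x),m(x,y))$ is min-leading on $D_a$ and dominated by $y$ on the other lines. Let $\mu_a$ be a canonisation of it for $G_a$.

(3) For an injective line, use $\lambda$. Otherwise $o\ne\mathrm{ll}$. Shift two tuples to have equal minima and apply $m$. ∎

**Lemma 4.** *Some member of $\mathcal C$ induces a cyclic operation on $A$.*

*Proof.* Suppose not. By (T6), there are disjoint nonempty sets $A_0,A_1\subseteq A$ such that every $f\in\mathcal C$ has an *index* $i$: on inputs from $A_0\cup A_1$, its value lies in the same set as its $i$-th argument.

The binary members of $\mathcal C$ of index $1$ form a monoid under $*$. It acts on $A_0\times A_1$ by $g\cdot(a,b)=(g(a,b),g(b,a))$. By finiteness, every pair can be moved to a *recurrent* pair, meaning one that can be reached again from each of its images.

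Fix a recurrent pair $(a,b)$. If some orbit of elements contains colours from both $A_0$ and $A_1$, choose $(a,b)$ with $D_a,D_b$ in one orbit. This is possible because polymorphisms preserve orbits.

**Step 1.** *There is a binary $g\in\mathcal C$ that is the first projection on the colours $\{a,b\}$ and satisfies*
$$g(D_a\times D_c)\text{ and }g(D_b\times D_c)\text{ share no fibre, for }c\in\{a,b\}.\tag{1}$$
*If $a,b$ belong to one component, $g$ can be chosen injective on it.*

For different components take $g(x,y)=x$. Otherwise $a,b$ belong to a bundle $C$. By Lemma 2, some binary $p_0\in\mathcal C$ is injective on $C$. Swapping its arguments if necessary, it has index $1$. By recurrence, some $p=g'*p_0$ fixes $(a,b)$. It is injective on $C$.

Put $\hat a=(a,0)$ and $\hat b=(b,0)$. Say that a binary $h\in\mathcal C$ *splits* if $h(\hat a,\hat a)$, $h(\hat a,\hat b)$ and $h(\hat b,\hat a)$ do not all lie in one fibre.

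Suppose no operation splits. Then on $(D_a\cup D_b)^2$ the position of $p$ is given by $p_C$, regardless of colours. So on $(D_a\cup D_b)^6$ the operation
$$p_i(\bar x)=p\bigl(x_i,p(x_1,p(x_2,\dots,p(x_5,x_6)\dots))\bigr)$$
has the colour of $x_i$, and its position is an injective function of the positions $\bar q$ of $\bar x$.

Fix an injection $\kappa:\mathbb Q^6\to\mathbb Q$ with coinfinite image. Choose colour-preserving endomorphisms $e_i$ such that $e_ip_i(\bar x)$ has position $\kappa(\bar q)$. Let $f$ be a canonisation of $s(e_1p_1,\dots,e_6p_6)$. By diagonal canonicity of $s$, the restrictions of $f$ and $s$ to $\{\hat a,\hat b\}^6$ agree up to an element of $G$. Normalise $f$. The restrictions now agree up to an automorphism that permutes colours.

No binary operation obtained from $f$ by identifying variables splits. Hence $s(\{\hat a,\hat b\}^6)$ lies in one fibre, namely $\{s(x,\dots,x):x\sim\hat a\}$. Apply (T2) to the fibre of $\hat a$. The automorphism $\beta$ fixes each of these elements $s(x,\dots,x)$. So $s$ satisfies the identity in (T2) on $\{\hat a,\hat b\}$ without $\beta$, and $f$ satisfies it on the colours $\{a,b\}$. This is impossible for an operation with an index.

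So some $h$ splits, and we may assume it has index $1$. Choose $h'$ such that $h'*h$ fixes $(a,b)$, and put $g=(p*h')*h$. Then $g$ fixes $(a,b)$ and is injective on $C$. Since $p*h'$ is injective on $C$, Lemma 1(2) shows that neither $g(\hat a,\hat b)$ nor $g(\hat b,\hat a)$ lies in the fibre of $g(\hat a,\hat a)$.

By Lemma 1(2) and canonicity, $g(D_a\times D_b)$ and $g(D_b\times D_a)$ therefore avoid all fibres meeting $g(D_a^2)$. These are also the fibres meeting $g(D_b^2)$. This proves (1).

**Step 2.** *No orbit contains colours from both $A_0$ and $A_1$.*

Otherwise $a,b$ belong to one bundle, and some $h\in H$ maps $a$ to $b$. Put $k(x,y,z)=g(g(x,y),g(x,z))$. By (1) and Lemma 1(2), the fibres meeting $k(D_a\times D_b\times D_b)$ avoid the images of the colour patterns $(a,a,b)$, $(a,b,a)$ and $(a,a,a)$. Hence they avoid the images of all constant patterns.

Compose $k$ with the automorphism that acts as $h$ on these fibres and trivially elsewhere, and canonise. We obtain a member of $\mathcal C$ with
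$$(a,b,b)\mapsto b,\qquad(a,b,a)\mapsto a,\qquad(a,a,b)\mapsto a.$$
It has no index, a contradiction.

Say that an element has *side* $l$ if its orbit contains a colour from $A_l$. By Step 2, an element has at most one side. Normalisation preserves sides, so every canonical polymorphism acts as a projection on sides for inputs from $D_a\cup D_b$.

**Step 3.** Call a tuple in $(D_a\cup D_b)^6$ *separated* if entries of different colours lie in different fibres. *If $\bar x,\bar y$ are separated and have opposite colours in every coordinate, then $s(\bar x)$ and $s(\bar y)$ have opposite sides.*

Moving $\bar y$ by $G$, assume that no position occurs in both tuples. For each occurring position $q$, choose an order embedding $\varepsilon_q$ of $\mathbb Q$ into a small interval around $q$, with these intervals pairwise disjoint. Fix $c\in\{a,b\}$.

For each $i$, choose a colour-preserving endomorphism $e_i$ as follows. For $d\in\{a,b\}$, it acts on the positions of $g(D_d\times D_c)$ as $\varepsilon_q$, where $q$ is the position of whichever of $x_i,y_i$ has colour $d$. There is no requirement if $D_d$ is a point. For different components the two requirements are independent. Within one bundle they are compatible by (1).

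Define $f(x,y,z)$ by substituting into the $i$-th argument of $s$ the term $e_ig(x,z)$ if $x_i\in D_a$, and $e_ig(y,z)$ otherwise. On $D_a\times D_b\times D_c$, the six arguments form a tuple in the $G$-orbit of $\bar x$. On $D_b\times D_a\times D_c$, they form a tuple in the $G$-orbit of $\bar y$. So a canonisation of $f$ acts on colours by
$$(a,b,c)\mapsto\mathrm{col}\,s(\bar x),\qquad(b,a,c)\mapsto\mathrm{col}\,s(\bar y).$$
It is a projection on sides, so both values have a side. The choice $c=a$ shows that they do not both have side $1$. The choice $c=b$ shows that they do not both have side $0$.

**Conclusion.** By Step 3, the side of $s(\bar x)$ for separated $\bar x$ depends only on the colours of $\bar x$. Precomposing the six arguments of $s$ with order embeddings into six disjoint intervals gives a canonical polymorphism. Hence, for one fixed $i$, the side of $s(\bar x)$ is that of $x_i$ for all separated $\bar x$.

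Take one element of $D_a$ and one of $D_b$, in different fibres. Substitute them in (T2) so that the two $i$-th arguments differ. The two values lie in one orbit but have different sides, a contradiction. ∎

## 4. Stable colourings

Let $\gamma$ be the cyclic operation on $A$ from Lemma 4. All algebras in this section are finite and belong to the variety generated by $(A;\gamma)$.

**Proposition 5.** *Let $V$ be finite and let $S\le A^V$ be nonempty. There is a nonempty $S^*\subseteq S$ with the following property. For all $c\in S^*$ and $v\in V$ there are $c^1,\dots,c^k\in S^*$ with $c^i_v=c_v$, and a term $\theta(x,y_1,\dots,y_k)$ in which $x$ occurs, such that*
$$\theta(w,c^1,\dots,c^k)=c\qquad\text{for all }w\in S\text{ with }w_v=c_v.$$

A nonempty subalgebra $B'\le B$ is *absorbing* if some term takes values in $B'$ whenever all but at most one of its arguments lie in $B'$. Absorption is transitive, and it passes to images and preimages under surjective homomorphisms [1].

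Call $B$ *absorption-free* if it has no proper absorbing subalgebra. Quotients of absorption-free algebras are absorption-free. So is a product of two of them: an absorbing subalgebra projects onto the first factor, and by idempotence each of its slices absorbs the second.

The Absorption Theorem [1] says that a subdirect subalgebra of a product of two absorption-free algebras is the full product if it is connected as a bipartite graph. It has the following consequence.

**(AT)** *If $B,U$ are absorption-free and $U$ is simple, then a subdirect subalgebra of $B\times U$ is either the full product or the graph of a homomorphism $B\to U$.*

Indeed, the connected components induce a congruence on $U$, which is either total or equality.

*Proof of Proposition 5.* Let the *stable* subalgebras of $S$ be the smallest family that contains $S$ and is closed under two steps:

- passing to an absorbing subalgebra;
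- passing from an absorption-free algebra to a class of a maximal proper congruence.

Let $S^*$ consist of those $c$ for which $\{c\}$ is stable. Every stable subalgebra meets $S^*$.

Fix $c\in S^*$ and a chain of such steps $S=B_0\supseteq\dots\supseteq B_r=\{c\}$. Let $\pi:S\to A$ be the projection to $v$. Put $T=\pi^{-1}(c_v)$ and $T_i=T\cap B_i$.

Consider a congruence step from $B_i$, with simple quotient $U$. By (AT), the image of $B_i$ in $\pi(B_i)\times U$ is the full product or the graph of a homomorphism $\psi$. Call the step *independent* or *dependent* accordingly.

*Claim. If $B$ is stable and $\pi(B)=\pi(B_i)$, then $B$ meets $S^*\cap T$.*

We use downward induction on $i$. For $i=r$ we have $B\subseteq T$. For $i<r$, it suffices to find a stable subalgebra inside $B$ with image $\pi(B_{i+1})$.

- For an absorbing step, take $B\cap\pi^{-1}(\pi(B_{i+1}))$.
- For an independent step, take $B$, since $\pi(B_{i+1})=\pi(B_i)$.
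- For a dependent step, let $B'$ be a minimal absorbing subalgebra of $B$. It is absorption-free. Since $\pi(B_i)$ is absorption-free, $\pi(B')=\pi(B_i)$. So $\psi\pi$ maps $B'$ onto $U$. Take the preimage in $B'$ of the class $B_{i+1}\in U$.

This proves the claim.

Call a unary polynomial *admissible* if it is given by a term in which $x$ occurs, with parameters from $S^*\cap T$. Admissible polynomials are closed under composition. It therefore suffices to find, for each $i$, one that maps $T_i$ into $T_{i+1}$.

For an absorbing step, take the absorbing term, put $x$ for one variable that occurs in it, and put $c$ for the others. For a dependent step we have $T_i=T_{i+1}$, so take $x$.

For an independent step, let $M\le U^U$ be generated by the identity map and all constant maps. It projects onto every coordinate. Adding one coordinate at a time and using (AT), we see that $M$ is absorption-free.

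The values of terms in which the identity generator occurs form a subalgebra of $M$, and this subalgebra absorbs $M$ with respect to $\gamma$. So it equals $M$. Hence some polynomial over $U$ in which $x$ occurs is constant with value $B_{i+1}$.

Each class in $U$ is stable and has image $\pi(B_i)$. By the claim, it contains an element of $S^*\cap T_i$. Lift the parameters of the polynomial to such elements. The result is admissible and maps $T_i$ into $T_{i+1}$. ∎

## 5. The algorithm

Write an instance as a set $V$ of $n$ variables, with constraints $R_j\subseteq D^{K_j}$ on scopes $K_j\subseteq V$ of bounded size. Add the full constraint on every one- and two-element subset of $V$. Denote the added constraint on $\{u,v\}$ by $R_{uv}$. All the $R_j$ are $\mathcal K$-invariant, and they will remain so. Put
$$S=\{c\in A^V:c|_{K_j}\in\mathrm{col}(R_j)\text{ for all }j\},\qquad S_{vu}=\{(c_v,c_u):c\in S\}.$$
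These sets are invariant under the action of $\mathcal K$ on colours. By Lemma 4 and (T6), the sets $S_{vu}$ can be computed in polynomial time.

A *system* $W$ consists of finite nonempty sets $W_u$ for $u\in V$, and sets $W_j\subseteq\prod_{u\in K_j}W_u$ that project onto every factor. It is *strong* if the following hold for all $v\in V$ and $d\in W_v$.

- **(S1)** Some system $W'$ contained in $W$ has $W'_v=\{d\}$.
- **(S2)** There are sets $O_u\subseteq W_u$ and $O_j\subseteq W_j$ with $O_v=\{d\}$ such that, whenever $u\in K_j$, the set $O_u$ consists of the values occurring an odd number of times at coordinate $u$ of $O_j$.

Strong systems are closed under products, under images by maps $\varphi_u$ applied coordinatewise, and under projection to a subset of the variables. For (S1), apply the same construction to the subsystems. For (S2), take products of the sets $O$ in the first case. In the other two cases, keep the elements with an odd number of preimages in $O$.

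A *witness* for $r\in R_j$ is a strong system $W$ with $W_i\subseteq R_i$ for all $i$, with $W_j=\{r\}$, and with
$$(\mathrm{col}\,r_v,\mathrm{col}\,d)\in S_{vu}\qquad\text{for all }v\in K_j,\ u\in V,\ d\in W_u.\tag{2}$$
If $W^1,\dots,W^k$ witness $r^1,\dots,r^k\in R_j$ and $f\in\mathcal K$, then the image $f(W^1,\dots,W^k)$ of their product witnesses $f(r^1,\dots,r^k)$.

Let $D[n]$ consist of the points and all elements with position in $\{1,\dots,n\}$.

> **Algorithm.** Repeat the following steps.
>
> 1. Compute all sets $S_{vu}$.
> 2. For every $j$, find the tuples of $R_j$ that have a witness with all values in $D[n]$.
> 3. Replace each $R_j$ by the smallest $\mathcal K$-invariant relation containing these tuples.
> 4. Reject if some $R_j$ is empty. Otherwise, accept if nothing changed.

**Running time.** Each $R_j$ is a union of boundedly many $G$-orbits and can only shrink. So there are polynomially many rounds, and step 3 is a lookup in a finite table depending only on $\Gamma$.

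For step 2, fix $r$. Start with all values and tuples over $D[n]$ allowed by the constraints, by $W_j=\{r\}$ and by (2). Repeatedly enforce arc consistency and delete values that fail (S1) or (S2). Condition (S1) is an arc-consistency test, and (S2) is a linear system over $\mathbb F_2$. Every witness over $D[n]$ survives these deletions, and a final family with no empty set is a witness.

**Soundness.** Any solution can be moved into $D[n]$ by $G$. It then gives a system of singletons that witnesses each of its tuples. So satisfiable instances are accepted.

## 6. Accepted instances are satisfiable

Suppose the algorithm accepts, and consider the final relations. Each is generated by tuples with witnesses. Hence **every tuple of every $R_j$ has a witness**, though not necessarily inside $D[n]$. By (2), $S$ is nonempty.

Take $S^*$ from Proposition 5. For $c\in S$, let $R_j^c$ be the nonempty, $\mathcal K$-invariant set of tuples in $R_j$ coloured by $c$. We show that every $c\in S^*$ is the colouring of a solution.

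**Lemma 6.** *Let $c\in S^*$, and let $a=c_v$ be a colour of an infinite component $C$. There are $c^1,\dots,c^k\in S^*$ with $c^i_v=a$, and $f\in\mathcal C$ dominated on $C$ by its first argument, such that*
$$f(r,t^1,\dots,t^k)\in R_j^c$$
*whenever $t^i\in R_j^{c^i}$ for all $i$, and $r\in R_j$ satisfies $(a,\mathrm{col}\,r_u)\in S_{vu}$ for all $u\in K_j$.*

*Proof.* Take $\theta$ and the $c^i$ from Proposition 5, and let $g\in\mathcal C$ induce $\gamma$. Follow a path in $\theta$ from the root to an occurrence of $x$. At each node, rotate the arguments so that the path passes through the argument dominating $g$ on $C$. Since $\gamma$ is cyclic, the operation on $A$ is unchanged. Evaluating the rotated term with $g$ gives $f$. ∎

### Synchronising kernels

Fix $c\in S^*$. For variables whose colours belong to infinite components, write $u\equiv v$ if $u=v$ or every $r\in R_{uv}^c$ has $r_u\sim r_v$.

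**Lemma 7.** *The relation $\equiv$ is an equivalence relation, and the following hold for such variables.*

1. *If $u\equiv v$ and $u\ne v$, then every $r\in R_{uv}$ with $\mathrm{col}\,r_v=c_v$ has $r_u\sim r_v$.*
2. *For $u,v\in K_j$, we have $u\equiv v$ if and only if every $r\in R_j^c$ has $r_u\sim r_v$.*

*Proof.* Suppose $r\in R_{uv}$ has $\mathrm{col}\,r_v=c_v$ and $r_u\not\sim r_v$, and let $u,v\in K_j$. Take a witness $W$ for $r$ and any $r'\in W_j$. Then $r'$ extends $r$. By (2), Lemma 6 applies and gives a tuple $f(r',t^1,\dots,t^k)\in R_j^c$. At $v$ all arguments have colour $c_v$. So by Lemma 1(2), this tuple puts $u$ and $v$ in different fibres.

This proves the "if" direction of statement 2. Taking $R_j=R_{uv}$ proves statement 1.

Now suppose $u\equiv w\equiv v$, with $u,v\in K_j$ and $r\in R_j^c$. Take a witness $W$ for $r$ and some $d\in W_w$. If $w=u$, then $d=r_u$. Otherwise $(r_u,d)\in R_{uw}$, and statement 1 gives $r_u\sim d$. Likewise $r_v\sim d$, so $r_u\sim r_v$.

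Taking $w=u$ proves the rest of statement 2. Taking $R_j=R_{uv}$ proves transitivity. ∎

Let $R_j^\circ$ be the set of $t\in R_j^c$ such that $t_u\sim t_v$ implies $u\equiv v$ for variables coloured in injective components. This is the analogue of the relation $R'$ in [14].

By Lemma 1(2), $\lambda(t,t')$ separates every such pair that is separated by $t$ or by $t'$. Hence $R_j^\circ$ is nonempty by Lemma 7(2), and
$$\lambda(R_j^c,R_j^\circ)\subseteq R_j^\circ.$$

### Cutting at the minimum

A *line set* for $c$ is a nonempty $X\subseteq V$ on which $c$ is constantly the colour of a line. For $K_j\cap X\ne\varnothing$, let $T_j$ be the projection of $R_j^c$ to $K_j\cap X$.

A nonempty $F\subseteq X$ is *free in $X$* if every nonempty set $F\cap K_j$ is the min-set of a tuple of $T_j$. It is *good in $X$* if it is free and, when the line is injective, lies in one $\equiv$-class.

**Lemma 8.** *Let $c\in S^*$ and $Y\subseteq V$. Suppose every line set contained in $Y$ has a good subset. Then there is a map $\sigma:Y\to D$ such that every $R_j^\circ$ contains a tuple agreeing with $\sigma$ on $K_j\cap Y$.*

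*Proof.* The relations $R_j^\circ$ are invariant under $G$ and under permutations of the positions of each bundle. So it suffices to match the order type on each line and the partition into fibres on each bundle.

We use induction on $|Y|$. If $Y$ has no variable coloured by a line, assign the colours $c$ and choose positions that are equal exactly on $\equiv$-classes. By Lemma 7, every tuple of $R_j^\circ$ matches this assignment.

Otherwise let $X=Y\cap c^{-1}(a)$ be a line set, and let $F$ be good in $X$. Take an assignment for $Y\setminus F$ by induction. Extend it by giving $F$ one value in $D_a$ below all values used so far.

Only constraints meeting $F$ need attention. For such a constraint, take $t'\in R_j^\circ$ matching the old assignment, and $t\in R_j^c$ with min-set $F\cap K_j$ on $X\cap K_j$. Using $G$, arrange that:

- $t$ equals $0$ on $F\cap K_j$ and exceeds $3$ on $(X\setminus F)\cap K_j$;
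- the entries of $t'$ of colour $a$ lie in the interval $(1,2)$.

Put
$$t''=\lambda(\mu_a(t,t'),t')\in R_j^\circ.$$
By Lemma 3, $t''$ puts $F$ below $X\setminus F$, and it keeps all strict inequalities of $t'$ on $Y\setminus F$ in every line.

It remains to check equalities. On an injective line, all required equalities are between $\equiv$-equivalent variables, so they hold by Lemma 7(2). On a non-injective line, members of $\mathcal C$ depend only on their dominating argument. If $D_a$ is such a line, Lemma 3(2) shows that $\mu_a$ depends only on its first argument on $(-1,1)\times(1,2)$, and only on its second on $(3,\infty)\times(1,2)$. On any other non-injective line it depends only on its second argument. So the required equalities hold in $\mu_a(t,t')$, and $\lambda$ keeps them.

Finally, $t''$ and $t'$ have the same partition into fibres on each bundle, since both lie in $R_j^\circ$. ∎

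### Aligning minima

**Lemma 9.** *For every $c\in S^*$, every line set $X$ has a good subset.*

*Proof.* We use induction on $|X|$, simultaneously for all $c\in S^*$. Let $a$ be the colour of $X$ and fix $v\in X$. Put
$$E=\begin{cases}\{u\in X:u\equiv v\}&\text{if }D_a\text{ is injective},\\ \{v\}&\text{otherwise.}\end{cases}$$
If $D_a$ is injective and $E=X$, then $X$ itself is good by Lemma 7(2). We exclude this case.

**Step 1: a system that fixes $v$.** We find a strong system $W$ with $W_j\subseteq R_j$, and an element $d\in D_a$, such that:

- $(a,\mathrm{col}\,d')\in S_{vu}$ for all $u\in V$ and $d'\in W_u$;
- $W_u=\{d\}$ for all $u\in E$;
- if $D_a$ is injective, then $d\notin W_u$ for all $u\in X\setminus E$.

If $D_a$ is not injective, take a witness for a value of colour $a$ in the unary constraint on $v$.

Otherwise, for each $u\in X\setminus E$, take a witness for a tuple of $R_{uv}^c$ with distinct entries. Combine these systems by a nested composition of $\lambda$. The first property holds because $S_{vu}$ is invariant and $\lambda$ is idempotent on colours. The set $W_v$ is a singleton $\{d\}$, so the second property follows from Lemma 7(1). The third follows from Lemma 1(2).

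**Step 2: forcing the colours.** Take $f$ and $c^1,\dots,c^k$ from Lemma 6 for $c$ and $v$. Each $c^i$ lies in $S^*$, and $|X\setminus E|<|X|$. So the induction hypothesis and Lemma 8 give maps $\sigma^i:X\setminus E\to D$, together with tuples $t_j^i\in R_j^{c^i}$ that agree with $\sigma^i$ on $K_j\cap(X\setminus E)$. For $u\in E$ we have $c_u^i=a$, by $c^i_v=a$ and Lemma 7(1).

Put $d^*=f(d,\dots,d)$. For $u\in X$, define $\varphi_u$ on $W_u$ by
$$\varphi_u(x)=\begin{cases}d^*&u\in E,\\ f(x,\sigma^1(u),\dots,\sigma^k(u))&u\in X\setminus E.\end{cases}$$
Project $W$ to $X$ and apply these maps. This gives a strong system $W^*$ on $X$. We claim that $W_j^*\subseteq T_j$.

Let $r\in W_j$. By Lemma 6, the tuple $r'=f(r,t_j^1,\dots,t_j^k)$ lies in $R_j^c$. For $u\in K_j\cap(X\setminus E)$ we have $r_u'=\varphi_u(r_u)$. For $u\in K_j\cap E$ we have $r_u'=f(d,\bar y)$ for some $\bar y\in D_a^k$.

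If $D_a$ is not injective, then $f(d,\bar y)=d^*$, and the claim follows.

If $D_a$ is injective, then $r'$ is constant on $K_j\cap E$ by Lemma 7(2). For $u\in K_j\cap(X\setminus E)$ we have $r_u\ne d$. By Lemma 1(3), $r_u'$ is therefore not in the closed interval between that constant and $d^*$. Replacing the constant by $d^*$ thus preserves the order type of $r'$ on $K_j\cap X$. This proves the claim. In this case Lemma 1(2) also gives
$$d^*\notin W_u^*\qquad(u\in X\setminus E).\tag{3}$$

**Step 3: a common min-set.** Let $q$ be the least value occurring in $W^*$, say $q\in W_w^*$. For $r\in W_j^*$, the set $Z(r)=\{u:r_u=q\}$ is empty or is the min-set of $r$. Apply Lemma 3(3), using $\cap$ if the line is injective.

- For $\cup$, put $F=\{u:q\in W_u^*\}$. Then $F\cap K_j$ is the union of the sets $Z(r)$ for $r\in W_j^*$.
- For $\cap$, take $W'$ from (S1) for $(w,q)$, and put $F=\{u:W_u'=\{q\}\}$. Then $F\cap K_j$ is the intersection of the sets $Z(r)$ for $r\in W_j'$.
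- For $\triangle$, take $O$ from (S2) for $(w,q)$, and put $F=\{u:q\in O_u\}$. Then $F\cap K_j$ is the symmetric difference of the sets $Z(r)$ for $r\in O_j$.

In each case $w\in F$ and $F$ is free in $X$. If the line is not injective, we are done.

If it is injective, then (3) shows that $F$ cannot contain both $v$ and a variable of $X\setminus E$. So $F\ne X$, and by induction some $F'$ is good in $F$. For a constraint meeting $F'$, take $t\in R_j^c$ with min-set $F\cap K_j$ on $X\cap K_j$, and $t'\in R_j^c$ with min-set $F'\cap K_j$ on $F\cap K_j$. Since $\lambda$ is lexicographic, $\lambda(t,t')$ has min-set $F'\cap K_j$ on $X\cap K_j$. Hence $F'$ is good in $X$. ∎

**Proof of the Theorem.** Suppose $\Gamma$ does not pp-construct $K_3$, and pass to the normal form of Section 2. The algorithm runs in polynomial time and accepts all satisfiable instances. If it accepts, choose $c\in S^*$. Lemma 9 and Lemma 8, with $Y=V$, give a solution.

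If $\Gamma$ pp-constructs $K_3$, then its CSP is NP-hard [2]. It is in NP by (T3) applied to $\Gamma$ itself: a solution can be chosen in $D[n]$, and each constraint can be checked from the colours and the order of the positions. ∎
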